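\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem}

\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\aut}{\mathrm{Aut}_{\K}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}
\title{On the automorphism group of $U_q(\g)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
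We determine the algebra automorphisms of the quantized enveloping algebra $U_q(\g)$ of every finite-dimensional simple Lie algebra $\g$, over any field of characteristic $0$ and for any $q$ which is not a root of unity. Each is a product of a sign automorphism, a diagram automorphism, one of Lusztig's braid automorphisms, and an automorphism multiplying the Chevalley generators by units. The proof passes through roots of unity to the dual Poisson--Lie group, and then to cyclic covers of the punctured disc which carries its cluster structure.
\end{abstract}

\noindent{\it Keywords:} quantized enveloping algebra; automorphisms; braid group; cluster variety; theta function.

\smallskip
\noindent{\it 2020 Mathematics Subject Classification:} 17B37, 16W20, 13F60, 17B63.

\section*{Introduction}

Enveloping algebras tend to have very large automorphism groups, while their quantum analogues are expected to be rigid. The first evidence came from Alev and Chamarie~\cite{AC}, who found the automorphisms of $U_q(\mathfrak{sl}_2)$. Fleury~\cite{Fl} then treated the quantum Borel algebras. Andruskiewitsch and Dumas~\cite{AD} observed that $\aut U_q(\g)$ was known only in type $A_1$, and proposed a description of the automorphisms of the positive part $U_q^+(\g)$. Launois and Lopes~\cite{LL} confirmed it for $\mathfrak{sl}_4$, and Yakimov~\cite{Y} proved it in general.

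For the whole quantum group the question has remained open; see \cite[Problem 1.2]{LY}. It is of a different nature. The automorphisms of $U_q^+(\g)$ preserve degrees, but Lusztig's braid group action~\cite{Lu} gives automorphisms of $U_q(\g)$ of arbitrarily large degree. So one needs a way of recovering a braid from an abstract automorphism. The closest result is that of Wang~\cite{W}, who recently found the possible restrictions of an automorphism to the Cartan part and to the center. This leaves open the kernel of restriction, which contains the image of the pure braid group.

We solve the problem in all types. The four families below are defined in Section~\ref{SS:fam}.

\begin{mainthm}
Let $\K$ be a field of characteristic $0$, let $q\in\K^*$ not be a root of unity, and let $\g$ be a finite-dimensional simple Lie algebra. Every $\K$-algebra automorphism of $U_q(\g)$ has the form $\sigma\circ\eta\circ T_b\circ\kappa$, where $\sigma$ is a sign automorphism, $\eta$ a diagram automorphism, $T_b$ a braid automorphism and $\kappa$ a rescaling.
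\end{mainthm}

Here is an outline. Reducing modulo primes at which $q$ becomes a root of unity, we show in Section~\ref{S:aut} that it suffices to prove a statement about Poisson automorphisms, Theorem~\ref{T:cl}. In type $A_2$ this concerns a cubic surface, whose automorphisms go back to \`El'-Huti~\cite{E}. In general it concerns the cluster variety which Goncharov and Shen~\cite{GS} attach to a punctured disc with two marked points. An automorphism carries a cluster torus to some other open torus. The main step, in Section~\ref{S:lift}, lifts this torus to the $n$-fold cover of the disc. There the images of certain Chevalley generators become functions of a bounded number of consecutive marked points. In Section~\ref{S:red} we use braids to lower that number to one.

We rely on the work of De Concini, Kac and Procesi~\cite{DK,DKP} at roots of unity, on the cluster structures of~\cite{GS,S}, and on the theory of theta functions~\cite{GHKK}, including the valuative independence theorem of Cheung, Magee, Mandel and Muller~\cite{CMMM}. The statements used are listed in Sections~\ref{SS:root}, \ref{SS:cl} and~\ref{SS:theta}. Several ideas are also borrowed. Reduction to the center in positive characteristic follows the treatment of Weyl algebras in~\cite{T,BK}. Transporting valuative independence by means of the volume form also appears in~\cite{F}. The invariant $\delta$ of Section~\ref{S:red} and its alternating sum are modelled on~\cite{KKOP}. The final induction imitates the classification of spherical objects in~\cite{BDL,HW}, although no categories are used.

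\section{Basic aspects of $U_q(\g)$}

Fix $\K$ and $q$ as in the theorem. Let $\Phi$ be the root system of $\g$, with simple roots $\alpha_i$ ($i\in I$), rank $r$, Weyl group $W$, root lattice $Q$ and weight lattice $P$. Short roots have square length $2$, and $d_i=(\alpha_i,\alpha_i)/2$.

\subsection{Weights and degree}

Fix a lattice $Q\subseteq\Lambda\subseteq P$. The algebra $U=U_q(\g)$ has generators $E_i$, $F_i$ and $K_\mu$ ($\mu\in\Lambda$), with the usual relations~\cite{J}. It is graded by $Q$, and we write $U^0$ for the span of the $K_\mu$.

Filter $U$ by $\deg E_i=\deg F_i=1$ and $\deg K_\mu=0$. The associated graded algebra is a domain, so degrees add under multiplication. Hence the units of $U$ are the nonzero multiples of the $K_\mu$. A nonzero element of weight $\alpha_i$ has degree at least $1$, with equality only if it lies in $U^0E_i$. The same holds for $-\alpha_i$ and $F_i$.

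\subsection{Four families of automorphisms}\label{SS:fam}

\begin{itemize}
\item A character $\chi:\Lambda\to\K^*$ with all $\chi(\alpha_i)=\pm1$ gives the \emph{sign automorphism} $K_\mu\mapsto\chi(\mu)K_\mu$, $E_i\mapsto\chi(\alpha_i)E_i$, $F_i\mapsto F_i$.
\item A symmetry of the Dynkin diagram preserving $\Lambda$ gives a \emph{diagram automorphism}.
\item An element $b$ of the braid group of $W$ gives Lusztig's \emph{braid automorphism} $T_b$. It acts on $U^0$ through $W$.
\item Scalars $a_i\in\K^*$ and elements $\mu_i\in\Lambda$ with $(\mu_i,\alpha_j)=(\mu_j,\alpha_i)$ give the \emph{rescaling}
\[
K_\mu\mapsto K_\mu,\qquad E_i\mapsto a_iK_{\mu_i}E_i,\qquad F_i\mapsto a_i^{-1}F_iK_{-\mu_i}.
\]
The symmetry condition is exactly what the relations $[E_i,F_j]=0$, $i\neq j$, require.
\end{itemize}

\subsection{The Cartan part and the center}

For $\Lambda=Q$ the next lemma is essentially contained in~\cite{W}. We prove it in the generality we need.

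\begin{lemma}\label{L:cartan}
Let $\phi\in\aut U$.
\begin{itemize}
\item[\textup{(a)}] There are $\sigma$, $\eta$ and $T_b$ as above such that $(\sigma\eta T_b)^{-1}\phi$ fixes $U^0$ pointwise.
\item[\textup{(b)}] If $\phi$ fixes $U^0$ pointwise, then it preserves weights and fixes the center pointwise.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Since $\phi$ preserves units, $\phi(K_\mu)=\chi(A\mu)K_{A\mu}$ for some $A\in\mathrm{GL}(\Lambda)$ and some character $\chi$. The counit composed with $\phi^{-1}$ is a one-dimensional representation sending $K_\mu$ to $\chi(\mu)^{-1}$. So $\chi(\alpha_i)=\pm1$, and we may assume $\chi=1$.

Twist by $\phi$ a simple finite-dimensional module with regular highest weight in $Q$. The result is again simple, and its weights are obtained by applying the transpose $A^t$. In any simple module, consecutive weights on an edge of the weight polytope differ by a root. In the module we started with, every root occurs in this way. Thus $A^t\Phi=\Phi$, and $A$ is the product of a diagram symmetry and an element of $W$.

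(b) Weights are detected by conjugation with $U^0$. The Harish-Chandra projection from the weight zero part onto $U^0$ has kernel $\sum_{\beta>0}U_{-\beta}U_\beta$, so it commutes with $\phi$. It is injective on the center.
\end{proof}

\section{The automorphism group of $U_q(\g)$}\label{S:aut}

Colour the Dynkin diagram, $I=I_+\sqcup I_-$, so that adjacent vertices have different colours. Put $Z_i=E_i$ for $i\in I_+$ and $Z_i=F_i$ for $i\in I_-$.

\subsection{Recognising the rescalings}

\begin{proposition}\label{P:resc}
Let $\psi\in\aut U$ fix $U^0$ pointwise. If $\psi(Z_i)$ and $\psi^{-1}(Z_i)$ have degree $1$ for all $i$, then $\psi$ is a rescaling.
\end{proposition}
\begin{proof}
Let $i\in I_+$; the other case is symmetric. We have $\psi(E_i)=hE_i$ with $h\in U^0$, and the hypothesis on $\psi^{-1}$ makes $h$ a unit. The element $u=\psi(F_i)-F_ih^{-1}$ has weight $-\alpha_i$ and commutes with $E=\psi(E_i)$.

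Consider a finite-dimensional $U$-module of type $1$ as a module over the copy of $U_{q^{d_i}}(\mathfrak{sl}_2)$ generated by $E$, $\psi(F_i)$ and $K_{\pm\alpha_i}$. If $v$ is a lowest weight vector of weight $-m$, then $uv$ has weight $-m-2$ and is killed by $E^{m+1}$. So $uv=0$, and $u$ kills the module. These modules separate the elements of $U$ \cite[5.11]{J}, so $u=0$.
\end{proof}

\subsection{The classical counterpart}\label{SS:M}

Let $G'$ be the split simply connected group of type $\g$, with maximal torus $T'$, opposite maximal unipotent subgroups $N_\pm$ and fundamental characters $\chi_i$. Let $\LL$ be an algebraically closed field. Call $(t,\lambda)\in T'(\LL)^2$ \emph{generic} if its $2r$ coordinates are algebraically independent over the prime field, and put
\[
M=\{g=u_+tu_-\mid u_\pm\in N_\pm,\ \chi_i(g)=\chi_i(\lambda)\text{ for all }i\}.
\]
The torus $T'$ acts on $M$ by conjugation. The dual Poisson--Lie group covers the big cell $N_+T'N_-$, and its bracket induces an $\LL$-bilinear bracket on $\LL[M]^{T'}$. Let $z_i$ be the $\alpha_i$-coordinate of $u_+$ if $i\in I_+$, and the $(-\alpha_i)$-coordinate of $u_-$ if $i\in I_-$.

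For $w\in W$ write $u_+=pp'$ with $p\in N_+\cap wN_-w^{-1}$ and $p'\in N_+\cap wN_+w^{-1}$. The \emph{tilt} $\tau_w(g)=\dot w^{-1}p^{-1}gp\dot w$ is an automorphism of the big cell which replaces $t$ by $w^{-1}t$. We use the same letter for its action on functions.

\begin{theorem}\label{T:cl}
Suppose that $r\geq2$, that $\LL$ has characteristic $0$ and that $(t,\lambda)$ is generic. Then $M$ is smooth and irreducible. Let $\varphi$ be a $T'$-equivariant automorphism of $\LL[M]$ preserving the bracket of invariants. Then there is a product $\tau$ of tilts and their inverses, with trivial image in $W$, such that $\tau\varphi(z_i)\in\LL^*z_i$ for all $i$.
\end{theorem}

This is proved in Sections~\ref{S:cl}--\ref{S:red}, independently of the rest of the present section.

\subsection{Reduction to roots of unity}\label{SS:root}

Assume here that $r\geq 2$, that $\Lambda=P$ and that $\phi\in\aut U$ fixes $U^0$ pointwise. The center of $U$ is generated by the quantum traces $c_1,\dots,c_r$ of the fundamental modules.

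Choose $f\in\Z[v]$, a product of an integer and cyclotomic polynomials, such that over $\Z[v^{\pm1},f^{-1}]$ the PBW monomials span a ring which contains the $c_i$ and is stable under the braid group. Choose a finitely generated subring $\OO\subset\K$, containing $q^{\pm1}$, $f(q)^{-1}$ and $(q-1)^{-1}$, over which $\phi^{\pm1}$ are defined.

\begin{lemma}\label{L:primes}
Let $0\neq a\in\OO$. For every sufficiently large prime $\ell$ there is a maximal ideal $\m\not\ni a$ modulo which $q$ has order $\ell$.
\end{lemma}
\begin{proof}
The equation $x+y=1$ has finitely many solutions in units of $\OO[a^{-1}]$, by~\cite{La}. So $1-q^\ell$ is not a unit of this ring for large $\ell$. Take a maximal ideal containing it.
\end{proof}

Fix such an $\m$, with $\ell$ and the residue characteristic both large; they are necessarily distinct. Let $k$ be an algebraic closure of $\OO/\m$, let $U_k$ be the reduction of $U$, and let $\mathcal Z$ be its center. Degrees still add in $U_k$. We use the following results of~\cite{DK,DKP}; for the last see \cite[\S7.5]{DKP} and~\cite{Bo}.
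\begin{itemize}
\item[(R1)] The elements $E_\beta^\ell$, $F_\beta^\ell$ ($\beta\in\Phi^+$) and $K_\mu^\ell$ generate a central subalgebra $\mathcal Z_0$. The PBW monomials with exponents in $[0,\ell)$ form a $\mathcal Z_0$-basis of $U_k$, and $\mathcal Z$ has rank at most $\ell^r$ over $\mathcal Z_0$.
\item[(R2)] $\Spec\mathcal Z_0$ is the cover of $N_+T'N_-$ obtained by extracting a square root of $t$. Its bracket is a nonzero multiple of that of the dual Poisson--Lie group, and $Z_i^\ell$ is $z_i$ up to a unit.
\item[(R3)] The functions $\chi_i$ lie in $k[c_1,\dots,c_r]$, and this inclusion is the $\ell$-th power map of $T'/W$.
\item[(R4)] The generator $T_i$ preserves $\mathcal Z_0$. It acts there as $\tau_{s_i}^{\pm1}$, up to multiplying weight vectors by units.
\end{itemize}
These results are stated over $\mathbb{C}$. The identities involved have coefficients in $\Z[\zeta,1/\ell f(\zeta)]$, where $\zeta$ is a primitive $\ell$-th root of unity, so they persist in $U_k$. The rank bound also persists: the leading PBW exponent of a central element lies in the kernel modulo $\ell$ of a fixed integer matrix of corank $r$.

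Put $S=k[K_\mu^\ell,c_i]$ and $S_0=k[K_\mu^\ell,\chi_i]$, and let $F$ be the fraction field of $S$. By (R3), $S$ is generically separable over $S_0$, with basis the monomials $c^a=\prod c_i^{a_i}$, $0\leq a_i<\ell$. The generic point of $\Spec S$ gives a generic pair $(t,\lambda)$ over $\overline F$.

\begin{proposition}\label{P:red}
We have $\mathcal Z\otimes_SF=F[M]$. On this ring $\phi$ induces a $T'$-equivariant $F$-automorphism preserving the bracket of invariants. It and its inverse are given by polynomials of degree bounded independently of $\m$.
\end{proposition}
\begin{proof}
By (R2) and (R3), $F[M]=\mathcal Z_0\otimes_{S_0}F$. This is a normal domain, since the first assertion of Theorem~\ref{T:cl} spreads out to large characteristic. It has rank $\ell^r$ over $\mathcal Z_0$, so by (R1) the ring $\mathcal Z\otimes_SF$ is a finite birational extension of it. Hence the two are equal. By Lemma~\ref{L:cartan}, $\phi$ fixes $S$ and preserves weights.

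Put $h=q^\ell-1$. If $y\in U_{\OO_\m}$ is central modulo $h$, then $h^{-1}[\,\cdot\,,y]$ is an $\OO_\m$-linear derivation. So $h^{-1}[\,\cdot\,,\cdot\,]$ induces a biderivation on the $k$-span of the reductions of such elements. This span contains $\mathcal Z_0$ and $S$, and $\phi$ preserves both it and the biderivation. On $\mathcal Z_0$ we obtain the bracket of (R2).

Let $\mathrm{tr}$ be the trace of $\mathcal Z$ over $\mathcal Z_0$. It is a nonzero multiple of the trace of multiplication on $U_k$, so it does not increase degrees. For $z\in\mathcal Z$ we have $z=\sum_a\mathrm{tr}(zc^a)c_a^\vee$, where the dual basis $(c_a^\vee)$ lies in $F$. If $z$ is $\phi^{\pm1}(E_\beta)^\ell$ or $\phi^{\pm1}(F_\beta)^\ell$, then $\deg(zc^a)$ is at most a constant times $\ell$. So $\mathrm{tr}(zc^a)$ has bounded degree in the coordinates $E_\beta^\ell$, $F_\beta^\ell$.
\end{proof}

\subsection{Determination of $\aut U_q(\g)$}

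The theorem of the introduction follows from Lemma~\ref{L:cartan}(a) and the next result.

\begin{theorem}
If $\phi\in\aut U$ fixes $U^0$ pointwise, then $T_b\phi$ is a rescaling for some pure braid $b$.
\end{theorem}
\begin{proof}
By Proposition~\ref{P:resc}, it suffices to find $b$ such that all $(T_b\phi)^{\pm1}(Z_i)$ have degree $1$. If $r=1$, then $\phi^{\pm1}(Z_1)\in UZ_1$ by weight. The coefficients must be units, so $b=1$ works. Let $r\geq2$. As $\phi$ preserves weights, it extends to the algebra with $\Lambda=P$, and we may work there.

Enumerate the nonzero elements of $\OO$. By Lemma~\ref{L:primes}, choose $\m_\nu$ avoiding the first $\nu$ of them, with $\ell_\nu\to\infty$. The residue characteristics tend to infinity. Let $\LL$ be a nonprincipal ultraproduct of the corresponding fields $\overline F$. It is algebraically closed of characteristic $0$ and carries a generic pair $(t,\lambda)$.

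The invariants on $M$ are generated by a fixed finite set of monomials. So, the degrees being bounded, the properties in Proposition~\ref{P:red} are first order. We obtain an automorphism $\varphi$ of $\LL[M]$ to which Theorem~\ref{T:cl} applies.

By (R4) and \L o\'s's theorem, there is a pure braid $b$ such that $\psi=T_b\phi$ satisfies $\psi(Z_i^\ell)\in F^*Z_i^\ell$, for all $i$, modulo infinitely many $\m_\nu$. Since $\psi$ is $F$-linear,
\[
\psi(Z_i)^\ell\,\psi^{-1}(Z_i)^\ell=Z_i^{2\ell}
\]
in these reductions. So $\psi^{\pm1}(Z_i)$ have degree $1$ modulo infinitely many $\m_\nu$. These ideals have intersection $0$, and therefore $\psi^{\pm1}(Z_i)$ have degree $1$ in $U$.
\end{proof}

\section{Cluster structures on punctured discs}\label{S:cl}

From now on $r\geq2$, $\kk=\overline\Q$, and $G$ is the adjoint group, with Borel subgroups $B_\pm=TN_\pm$. A sign attached to an index $m$ is $(-1)^m$.

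\subsection{The varieties $\PP_n$}

Put
\[
\PP=\PP_n=\{((b_m)_{m\in\Z/2n},A)\mid b_m\in B_\pm,\ A\text{ a flag fixed by }b_0b_1\cdots b_{2n-1}\},\qquad R=\kk[\PP].
\]
Define frames by $\gamma_{-1}=1$, $\gamma_m=\gamma_{m-1}b_m$, and flags by $B_m=\gamma_mB_\pm$. Consecutive flags are opposite. In this way $\PP_n$ is the moduli space of~\cite{GS} for a once-punctured disc with $2n$ marked points.

The variety $\PP$ is smooth and irreducible. It is proper over $\prod B_\pm$, and finite where the monodromy $b_0\cdots b_{2n-1}$ is regular, which holds outside codimension $2$. So $\PP\to\Spec R$ is proper and birational and contracts no divisor.

Write $t_m\in T$ for the diagonal part of $b_m$, $t=\prod t_m$, and $\lambda\in T$ for the eigenvalue of the monodromy on $A$. Let $e_{i,m}$ be the $\pm\alpha_i$-coordinate of $b_mt_m^{-1}$. The torus $H=T^{2n}$ acts by changing the frames, and \emph{homogeneous} always refers to this action. The \emph{weight} $\wt f\in Q$ of a homogeneous function is its weight for the diagonal $T$, normalised by $\wt\,e_{i,m}=\pm\alpha_i$. A homogeneous function of weight $0$ is an $H$-invariant times a monomial in the $t_m$.

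A \emph{window} is a set of at most $2n-4$ consecutive indices. The multiplication map from four or more alternating factors $B_\pm$ to $G$ is smooth and surjective. Its fibres are irreducible, being torus bundles over open subsets of products of flag varieties. Hence the projection
\begin{equation}\label{E:window}
\PP_n\longrightarrow\Big(\prod_{m\text{ in a window}}B_\pm\Big)\times G/B_+,
\end{equation}
which records $A$ in a frame of the window, is smooth and surjective with irreducible fibres.

For $w\in W$ factor $b_m=p_mp'_m$, with $p_m\in B_\pm\cap wB_\mp w^{-1}$ and $p'_m\in N_\pm\cap wN_\pm w^{-1}$. The \emph{tilt} $\tau_w$ is the automorphism
\begin{equation}\label{E:tilt}
b_m\longmapsto\dot w^{-1}p'_mp_{m+1}\dot w,\qquad A\longmapsto\dot w^{-1}p_0^{-1}A.
\end{equation}
For $n=1$ it induces on $g=b_0b_1$ the tilt of Section~\ref{SS:M}, up to multiplying weight vectors by units.

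Finally, $\PP_1$ embeds in $\PP_n$ as the sequences of period $2$. We write $\rho$ for restriction to $\PP_1$. It commutes with tilts.

\subsection{The cluster structure}\label{SS:cl}

Join $B_m$ to $B_{m+1}$ by the gallery $\gamma_mw_jB_\pm$, where the $w_j$ are the prefixes of the bipartite reduced word for $w_0$ beginning with $I_\pm$. The associated ordering of $\Phi^+$ begins with the simple roots in $I_\pm$ and ends with those in $I_\mp$. The types of the steps form a cyclic word. We use the following results.

\begin{itemize}
\item[(C1)] \cite{FG,GS} These galleries and the triangulation by radii define a cluster Poisson seed. Its monomials $x^g$ ($g\in L_0$) are homogeneous and satisfy $\{x^g,x^h\}=\{g,h\}x^{g+h}$. A power of each coordinate is a Laurent monomial in nearby $t_m$ and in minors $\Delta(A,B)$ pairing $A$ with nearby flags $B$ of the gallery. The unfrozen coordinates $y_k=x^{\varepsilon_k}$ ($k\in J$) generate the field of $H$-invariants. The seed of $\PP_n$ is a $\Z/n$-cover of that of $\PP_1$, compatibly with $\rho$.
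\item[(C2)] \cite{FG,GS} The set $J$ consists of the intervals between consecutive equal letters of the cyclic word, and its quiver is connected. The intervals of type $i$ form an oriented cycle of simple arrows, the $i$-th \emph{level}. For $k$ on this level put $d_k=d_i$; mutation at $k$ is governed by the integral linear form $\pi_k=\{\,\cdot\,,\varepsilon_k\}/d_k$. Let $\Gamma=\bigoplus\Z\varepsilon_k$, and let $\varpi_i$ be the sum of the $\varepsilon_k$ on level $i$. The $x^{\varpi_i}$ are coordinates for $\lambda$, and the $\varpi_i$ span $\{a\in\Gamma\mid\{L_0,a\}=0\}$. On $\PP_1$ one has $\{e_{i,0},t^{\alpha_i}\}=\pm2d_i\,e_{i,0}t^{\alpha_i}$.
\item[(C3)] \cite[Thms.\ 1.1, 1.2]{S} The ring $R$ is the intersection of the Laurent rings of all seeds, or equivalently of one seed and its neighbours. For $n=1$ its bracket induces that of the dual Poisson--Lie group.
\item[(C4)] \cite{GS} Rotation of the marked points, the involution $*$ given by $-w_0$, the action of $W$ on $A$, and the braid group act on $R$ by quasi-cluster Poisson automorphisms. Up to multiplying homogeneous functions by units, the braid group acts by tilts. The composite $D$ of rotation by one step, $*$ and $w_0$ is the Donaldson--Thomas transformation, and it is realised by a reddening sequence of mutations.
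\end{itemize}

On the $b_m$, the map $D$ shifts the index by one and applies a Chevalley involution. So it reverses weights, and up to units it commutes with tilts and $D^2$ generates the deck group $\Z/n$.

\subsection{Theta functions}\label{SS:theta}

Enlarge $L_0$ to $L=L_0\oplus\Z^J$ by adjoining variables $x_k$, and extend the form so that $\pi=(\pi_k):L\to\Z^J$ is the identity on the second summand. Let $\A\subset\kk[L]$ consist of the elements whose component with $\pi_k=-j$ is divisible by $(1+y_k)^j$, for all $k$ and all $j>0$. Up to adjoining units, this is the upper cluster algebra with principal coefficients. We have $R=\A\cap\kk[L_0]$.

Put $\Gamma^+=\sum\N\varepsilon_k$ and $\langle\xi,a\rangle=\sum d_k\xi_ka_k$ for $\xi\in\R^J$ and $a\in\Gamma$, so that $\{g,a\}=\langle\pi g,a\rangle$. Call $\xi$ \emph{generic} if it is orthogonal to no nonzero $a\in\Gamma^+$. For such $\xi$, the scattering diagram gives an automorphism $\p_\xi$ of $\kk[L]\otimes_{\kk[y]}\kk[[y]]$, the product of the wall-crossings from the positive orthant to $\xi$. Write $\p_-$ for its value on the negative orthant. Items (S1)--(S3) are from~\cite{GHKK}, in particular Theorems 0.3 and 1.13, Proposition 0.14 and the proof of Proposition 6.4. Their hypotheses hold by (C4).

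\begin{itemize}
\item[(S1)] Wall functions are products of factors $1+x^a$ with $a\in\Gamma^+$. Each $\p_\xi$ is the exponential of a Hamiltonian $\sum c_ax^a$. It preserves the bracket and the logarithmic volume form. In $\p_-=(\p_-\p_\xi^{-1})\p_\xi$, the Hamiltonians of the two factors involve only $a$ with $\langle\xi,a\rangle>0$ and $\langle\xi,a\rangle<0$ respectively, and this determines the factors.
\item[(S2)] $\A$ has a basis $\theta_g$ ($g\in L$) with nonnegative structure constants. We have $\p_\xi\theta_g\in x^g(1+\sum_{a\in\Gamma^+\setminus0}\N x^a)$, and $\theta_{g+c}=x^c\theta_g$ for $c\in\ker\pi$.
\item[(S3)] If $h\neq g$, then $x^h$ does not occur in $\p_\xi\theta_g$ for generic $\xi$ sufficiently near $\pi h$.
\item[(S4)] \cite[Thm.\ 1.1]{CMMM} For a monomial valuation $v$, one has $v(\sum c_g\theta_g)=\min_{c_g\neq0}v(\theta_g)$.
\end{itemize}

Statement (S4) extends from integral to real weights by continuity. The Hamiltonians in (S1) involve only $a$ with connected support, since these span a Lie algebra containing the initial Hamiltonians. By (C4), $\p_-^{-1}$ sends the monomials of $\kk[L_0]$ to the monomials of the seed obtained by $D^{\pm1}$. Replacing $D$ by its inverse if necessary,
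\begin{equation}\label{E:DT}
D=\iota\,\p_-\quad\text{on }\kk(y),\qquad\text{where }\iota(y_k)=y_k^{-1}.
\end{equation}

Extend $\rho$ to $\kk[L]$ by sending each $x_k$ to the variable below it. Distinct vertices in one $\Z/n$-orbit are never adjacent, so their divisibility conditions multiply. Hence $\rho$ maps the algebra $\A$ of $\PP_n$ into that of $\PP_1$.

\subsection{Charts}

Let $C=L_0\cap\ker\pi$, so that the units of $R$ are the multiples of the $x^c$, $c\in C$. An embedding of $\kk[C]$ in an algebraically closed field $\LL$ defines a \emph{generic fibre} $\PP_\LL$. A \emph{chart} of $\PP$ or $\PP_\LL$ is an open subset identified with a torus minus a subset of codimension at least $2$. Its \emph{boundary} is the set of prime divisors which miss it. Let $\Omega$ be the invariant volume form of the initial torus.

\begin{lemma}\label{L:chart}
The form $\Omega$ has no zero or pole on $\PP$. A birational morphism from a torus to $\Spec R$ which pulls $\Omega$ back to an invariant form defines a chart. In particular every seed defines a chart.
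\end{lemma}
\begin{proof}
By (C3), each prime divisor of $\Spec R$, and so of $\PP$, is a divisor of the initial torus or of a neighbour. Mutations preserve $\pm\Omega$, which gives the first claim. A morphism as stated lifts to $\PP$ outside codimension $2$. The lift is birational and \'etale, hence an open immersion.
\end{proof}

The boundary of the initial chart thus consists of the divisors $D_k=\{1+y_k=0\}$ of the neighbouring tori, and $x^g$ has order $\pi_k(g)$ along $D_k$. For each $k$, some $\pi_j(\varepsilon_k)$ equals $\pm1$. This is clear on levels of length at least $3$. The only shorter level occurs for $A_2$ and $n=1$, where one uses an arrow to the other level. So $\varepsilon_k$ is primitive in $L_0/C$, and $D_k$ stays irreducible in $\PP_\LL$. It follows that
\[
\A_\LL:=\A\otimes_{\kk[C]}\LL=\bigoplus_{m\in\Z^J}x^mH^0\big(\PP_\LL,\textstyle\sum m_kD_k\big).
\]
We call elements of the summands \emph{sections}. Since the $D_k$ generate the class group, $\A_\LL$ is factorial, and its prime sections up to units correspond to the prime divisors of $\PP_\LL$. The same holds for $\A$ and $\PP$. By (S2), a theta function is part of a $\kk[C]$-basis of $\A$, so it is divisible by no nonunit of $\kk[C]$.

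\begin{lemma}\label{L:M}
After enlarging $\LL$, the variety $M$ of Theorem~\ref{T:cl} is a generic fibre of $\PP_1$. In particular it is smooth and irreducible.
\end{lemma}
\begin{proof}
Take a generic $s\in T$. Embed $M$ by $b_0=u_+ts$ and $b_1=s^{-1}u_-$, with $A$ the flag of eigenvalue $\lambda$. The image is a union of components of a generic fibre of $(t_0,t_1,\lambda)$. Since $L_0$ has rank $|J|+2r$, (C2) shows that $C$ has rank $3r$. So it suffices to show that units are constant on $M$.

Consider the Grothendieck--Springer variety of $G'$, over the big cell. There a unit is a multiple of $t^\mu\lambda^\nu$ with $\mu,\nu\in P\otimes\Q$. Each principal fundamental minor has a simple zero along some divisor where the others do not vanish, so $\mu\in P$. Restricting $\lambda^\nu$ to $T'$ gives $\nu\in P$.
\end{proof}

\begin{lemma}\label{L:seed}
For $n=1$ and for large $n$, there is a seed $\mathbf s$ such that each $e_{i,m}$ with $i\in I_\pm$ cuts out a boundary divisor of its chart. Each $x^{\varpi_i}$ is a product of at least two distinct unfrozen coordinates of $\mathbf s$.
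\end{lemma}
\begin{proof}
For such $(i,m)$, the cyclic word has two equal letters on either side of $B_m$, separated only by letters commuting with them. Call the vertex $k$ between them \emph{special}. It is joined only to its two neighbours on its level, which are distinct and not special. The coordinate $y_k$ is a cross-ratio on a projective line through $B_m$. It equals $-1$ exactly when $B_{m-1}$ and $B_{m+1}$ project to the same point of this line, that is, when $e_{i,m}=0$.

For large $n$ the function $e_{i,m}$ is prime, by \eqref{E:window}. So it is a unit times the prime section $x_k^{-1}x_{k'}(1+y_k)$, where $k'$ is one of the two neighbours. Restriction gives the same formula for $n=1$. Let $\mathbf s$ be obtained by mutating at all special vertices. In $\mathbf s$, the function $x^{\varpi_i}$ is the product of the coordinates at the nonspecial vertices of level $i$, and there are at least two of these.
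\end{proof}

\section{Lifting charts to cyclic covers}\label{S:lift}

\subsection{Charts and chambers}

We do not know that an arbitrary chart comes from a seed. The next two propositions make this unnecessary.

\begin{proposition}\label{P:chamber}
Consider a chart of a generic fibre $\PP_\LL$.
\begin{itemize}
\item[\textup{(a)}] Its boundary divisors are cut out by theta functions $\theta_{g_k}$ ($k\in J$), and the $\pi g_k$ form a basis of $\Z^J$. Let $\sigma$ be the cone they span.
\item[\textup{(b)}] If $\pi g,\pi h\in\sigma$, then $\theta_g\theta_h=\theta_{g+h}$.
\item[\textup{(c)}] The automorphism $\p=\p_\xi$ is the same for all generic $\xi$ in the interior $\sigma^\circ$. It satisfies $\p\theta_g=x^g$ for $\pi g\in\sigma$, and $\p(\A)\subset\kk[L]$. Moreover $x^h\in\p(\A)$ only if $\pi h\in\sigma$.
\end{itemize}
\end{proposition}
\begin{proof}
We proceed in three steps.

\smallskip\noindent$\bullet$ {\it Step 1: Valuations.}
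Let $v_0$ be a real valuation of $\LL$, trivial on $\kk$, with countable value group. Extend it to a monomial valuation $v$ in the coordinates $x'_j$ of the chart, with the $v(x'_j)$ rationally independent modulo $v_0(\LL^*)$. Such weights are dense.

Let $X_i$ be coordinates on the initial torus of $\PP_\LL$, and let $E$ be the matrix of their leading exponents in the $x'_j$. The logarithmic Jacobian $\mathcal J$ of the $X_i$ with respect to the $x'_j$ satisfies $v(\mathcal J-\det E)>0$. By Lemma~\ref{L:chart}, $\mathcal J$ is a scalar times a monomial. Since $v(\mathcal J)\geq0$ for all our $v$, it is a scalar. Taking $v_0$ trivial shows that it is a nonzero integer. Hence $\det E\neq0$ for every $v_0$ and $v$.

Now take $v_0$ injective on the lattice $C$. Then $v$ is also monomial in the initial chart, and the values $v(x^g)$, for $g\in L_0/C$, are distinct modulo $v_0(\LL^*)$.

\smallskip\noindent$\bullet$ {\it Step 2: Proof of \textup{(a)} and \textup{(b)}.}
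Let $f$ be a section with no zero on the chart. Write $f=\sum a_h\theta_h$ with $a_h\in\LL^*$ and the $h$ distinct modulo $C$. By (S4), distinct theta functions have distinct leading exponents. So the leading exponents of our $\theta_h$ are distinct modulo $C$, and the terms $a_h\theta_h$ have distinct values. Thus $v(a_h\theta_h/f)\geq0$ for all our $v$. But $\theta_h/f$ is a Laurent polynomial on the chart, so it is constant. Hence $f\in\LL^*\theta_h$.

So the boundary divisors are cut out by theta functions $\theta_{g_k}$, and any product of these is a theta function times an element of $\kk[C]$. That element is a unit, since no prime of $\kk[C]$ divides a theta function. Comparing lowest terms gives $\prod\theta_{g_k}^{j_k}=\theta_{\sum j_kg_k}$.

Inverting the $\theta_{g_k}$ in $\A_\LL$ gives the ring of sections over the chart, which is a Laurent ring. Its units are generated by those of $\A_\LL$ and the $\theta_{g_k}$. Comparing ranks, there are $|J|$ of the latter. Every $\theta_h$ is a Laurent polynomial in them, with coefficients in $\kk[\ker\pi]$ by (S2). Its lowest term shows that $\pi h\in\sum\Z\,\pi g_k$. This proves (a) and (b).

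\smallskip\noindent$\bullet$ {\it Step 3: Proof of \textup{(c)}.}
Let $\p$ be the formal automorphism fixing $\kk[\ker\pi]$ and sending each $\theta_{g_k}$ to $x^{g_k}$. By Step 2 it has the stated properties, and it remains to show that $\p=\p_\xi$.

Fix $N$. Remove from $\sigma^\circ$ the hyperplanes $a^\perp$ with $a\in\Gamma^+\setminus0$ of degree at most $N$, and let $\sigma'$ be the component containing $\xi$. Up to degree $N$, the automorphism $\p_\xi$ is constant on $\sigma'$. Let $\pi g\in\sigma'$, and suppose that $x^{-g}\p_\xi\theta_g-1$ has a term $cx^a$ of degree at most $N$. Take one of least degree. By (b), $x^{jg+a}$ has coefficient $jc$ in $\p_\xi\theta_{jg}$. For large $j$ we have $\pi(jg+a)\in\sigma'$, contradicting (S3). These $g$ generate $L$, so $\p_\xi$ and $\p$ agree up to degree $N$.
\end{proof}

\begin{proposition}\label{P:finite}
If $\xi$ is generic and $\p_\xi(\A)\subset\kk[L]$, then $\p_\xi$ is the automorphism $\p$ attached to a chart.
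\end{proposition}
\begin{proof}
The map $\p_\xi$ embeds $K=\kk(L_0)$ in a second copy $K'$ of itself, with logarithmic Jacobian $1$. We first show that this finite extension has degree $1$.

Let $v$ be a monomial valuation of $K$, injective on $L_0$, with all $v(y_k)>0$. Any extension $v'$ to $K'$ comes from an embedding of $K'$ in the field of Hahn series with exponents in $L_0\otimes\Q$. As in Step 1 above, the leading exponents of the coordinates of $K'$ have determinant $1$. So $v'$ is monomial. Since $x^h$ occurs in $\p_\xi\theta_h$,
\[
v'(x^h)\geq v'(\p_\xi\theta_h)=v(\theta_h)=v(x^h)\qquad(h\in L_0).
\]
Replacing $h$ by $-h$ gives equality. So $v$ has a unique extension, with the same value group and residue field. The residue characteristic is $0$, and hence $K'=K$.

By Lemma~\ref{L:chart}, $\p_\xi:R\to\kk[L_0]$ defines a chart. Let $Z$ be a prime divisor meeting it. For a section $f$ of degree $m\in\Z^J$, the difference $\mathrm{ord}_Z(x^{-m}\p_\xi f)-\mathrm{ord}_Z(f)$ is a linear function of $m$ alone. As $\Spec R$ is affine, every degree contains a section not vanishing on $Z$. So this linear function is nonnegative, hence zero. Thus $\p_\xi\theta_{g_k}$ has no zeros, for each boundary section $\theta_{g_k}$, and it must be $x^{g_k}$.
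\end{proof}

\subsection{The chart defined by an automorphism}

Let $\varphi$ be as in Theorem~\ref{T:cl}. By Lemma~\ref{L:M}, it carries the chart $\mathbf s$ to a chart of a generic fibre of $\PP_1$. Let $g_k$, $\sigma$ and $\p$ be attached to this chart, with the numbering inherited from $\mathbf s$. By Lemma~\ref{L:seed}, each $\varphi(z_i)$ is a multiple of some $\theta_{g_k}$ with $g_k\in L_0$ and $d_k=d_i$.

\begin{lemma}\label{L:dual}
There are $a_k\in\Gamma$ with $\{g_j,a_k\}=d_k\delta_{jk}$. The forms $\langle\,\cdot\,,\varpi_i\rangle$ are positive on $\sigma^\circ$. For each $k$ there is a generic $\xi_k$, at which these forms are also positive, such that $\p_{\xi_k}\p^{-1}$ fixes $x^{g_j}$ for $j\neq k$ and its Hamiltonian involves $x^{a_k}$ or $x^{-a_k}$.
\end{lemma}
\begin{proof}
Write $y'_k$ for the unfrozen coordinates of $\mathbf s$, with $\{y'_j,y'_k\}=\omega_{jk}y'_jy'_k$. Apply $\varphi$ to the mutation of $\mathbf s$ at $k$. The boundary sections of the resulting chart are the $\theta_{g_j}$ with $j\neq k$ and one more, $\theta_{g^*}$, which cuts out $1+\varphi(y'_k)=0$ on the first chart.

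The two cones share a facet. They lie on opposite sides of it, since otherwise $\p\theta_{g^*}$ would be a monomial. So their automorphisms differ by a wall-crossing along this facet. Hence $\p\theta_{g^*}=x^{g^*}f(x^a)$, where $a\in\Gamma^+$ is normal to the facet and $f$ is a polynomial over $\Q$. Here $a\notin C$, because $\theta_{g^*}$ has a zero on the first chart. Comparing with the binomial $1+\varphi(y'_k)$ shows that $f$ is a binomial and that
\[
\varphi(y'_k)\in\Q^*\,\p^{-1}(x^{a_k})
\]
for a multiple $a_k$ of $a$, with $x^{\pm a_k}$ the nonconstant monomial of $f(x^a)$. In particular $\{g_j,a_k\}=0$ for $j\neq k$.

The order of $y'_j$ along the $k$-th boundary divisor of $\mathbf s$ is $\omega_{jk}/d_k$. This is therefore the coefficient of $\pi g_k$ in $\pi a_j$. Since $\varphi$ and $\p$ preserve brackets,
\[
\omega_{jk}=\{a_j,a_k\}=(\omega_{jk}/d_k)\{g_k,a_k\}.
\]
Some $\omega_{jk}$ is nonzero, so $\{g_k,a_k\}=d_k$.

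Finally, $\varphi$ fixes $\lambda$. By Lemma~\ref{L:seed}, each $\varpi_i$ is then a sum of at least two distinct $a_k$. So $\langle\,\cdot\,,\varpi_i\rangle$ is positive on $\sigma^\circ$ and on the relative interior of each facet. Take $\xi_k$ just beyond the $k$-th facet.
\end{proof}

\subsection{The lifting theorem}

Choose a prime $p_0$ with all $d_i\in\{1,p_0\}$, and let $n$ be a power of $p_0$. In this subsection objects attached to $\PP_n$ carry a tilde, and $\R^J$ is the space of $\Z/n$-invariant vectors in $\R^{\tilde J}$.

\begin{theorem}\label{T:lift}
There is a $\Z/n$-invariant chart of $\PP_n$ whose boundary sections $\theta_{\tilde g_{k,m}}$ ($k\in J$, $m\in\Z/n$) form one orbit for each $k$ and satisfy, up to units,
\[
\rho(\theta_{\tilde g_{k,m}})=\theta_{g_k}.
\]
Moreover $\{\tilde g_{k,m},\tilde\Gamma\}\subseteq d_k\Z$.
\end{theorem}
\begin{proof}
We proceed in five steps.

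\smallskip\noindent$\bullet$ {\it Step 1: If $\xi\in\R^J$ is generic and all $\langle\xi,\varpi_i\rangle>0$, then $\rho\tilde\p_\xi=\p_\xi\rho$.}
The map $\rho$ intertwines the bracket with the sum of the translates of $x^{\tilde a}$ and the bracket with $x^{\rho\tilde a}$. So the invariant automorphisms $\tilde\p_\xi$ and $\tilde\p_-$ descend to automorphisms $\p'_\xi$ and $\p'_-$, which satisfy the sign conditions in (S1).

Since $D$ commutes with restriction, both $\p_-^{-1}$ and $(\p'_-)^{-1}$ send $x^g$, for $g\in L_0$, to the monomial with lowest term $x^g$ of one and the same seed. So $\p'_-$ and $\p_-$ differ by a Hamiltonian whose exponents are orthogonal to $L_0$. By (C2) these are nonnegative combinations of the $\varpi_i$. This correction is central and lies on the positive side of $\xi$. Uniqueness in (S1) gives $\p'_\xi=\p_\xi$.

\smallskip\noindent$\bullet$ {\it Step 2: $\tilde\p_\xi$ is constant on an open cone $\Sigma\subset\R^{\tilde J}$ containing $\sigma^\circ$.}
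Let $\xi_-$ and $\xi_+$ be generic points of $\sigma^\circ$, and let $\xi'\in\R^{\tilde J}$ be generic with $\xi_-<\xi'<\xi_+$ in every coordinate. A decreasing path from $\xi_+$ through $\xi'$ to $\xi_-$ crosses all walls in the same direction. If it crosses any, then by (S1) the lowest part of the Hamiltonian of $\tilde\p_{\xi_-}\tilde\p_{\xi_+}^{-1}$ is nonzero, with coefficients of one sign. It then survives restriction. But by Step 1 this automorphism descends to the identity. So $\tilde\p_{\xi'}=\tilde\p_{\xi_+}$. Let $\Sigma$ be the union of these open boxes, and let $\tilde\p$ be the common value.

\smallskip\noindent$\bullet$ {\it Step 3: $\tilde\p$ is attached to a chart.}
Each series $\tilde\p\theta_h$ has nonnegative coefficients and restricts to the Laurent polynomial $\p\rho(\theta_h)$. So it is a Laurent polynomial, and Proposition~\ref{P:finite} applies. Let $\tilde\sigma$ be the cone of the resulting chart. Both are $\Z/n$-invariant.

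\smallskip\noindent$\bullet$ {\it Step 4: $\tilde\sigma\cap\R^J=\sigma$.}
If $\pi h\in\tilde\sigma$, then $x^{\rho h}=\p\rho(\theta_h)$, so $\pi\rho h\in\sigma$. The average of the translates of $\pi h$ is $\pi\rho h/n$. Hence $\tilde\sigma\cap\R^J\subseteq\sigma$. This slice has full dimension, because it contains an interior point of $\tilde\sigma$.

Suppose that the inclusion is strict. Then there is $h$ with $\pi h\in\sigma^\circ$ lying on a facet of $\tilde\sigma$, say the one opposite to $\pi\tilde g$. For large $j$, all the exponents of
\[
\tilde\p(\theta_{-\tilde g}\theta_{jh})=x^{jh}\,\tilde\p\theta_{-\tilde g}=\sum c_ex^e
\]
have $\pi e\in\Sigma$. By (S3) and Step 2, $c_e$ is the coefficient of $\theta_e$ in $\theta_{-\tilde g}\theta_{jh}$. Positivity in (S2) then forces $\tilde\p\theta_e=x^e$ for all these $e$. Taking $e=jh-\tilde g$, we find that $\theta_{\tilde g}$ divides $\theta_{jh}$. This is false, since $\theta_{jh}$ is a product of other primes. So the slice is $\sigma$.

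The averages of the orbits of generators of $\tilde\sigma$ are linearly independent and span $\sigma$. So these orbits correspond to the rays of $\sigma$. Since $\rho$ is surjective on lattices, the images of the generators are primitive, that is, they are the $\pi g_k$. There are $n|J|$ generators, so the orbits are free. This proves the first assertion.

\smallskip\noindent$\bullet$ {\it Step 5: Divisibility.}
Take $\xi_k$ as in Lemma~\ref{L:dual} and let $j\neq k$. The series $\tilde\p_{\xi_k}\theta_{\tilde g_{j,m}}$ has nonnegative coefficients and restricts to a monomial, so it is $x^{\tilde g_{j,m}}$. Hence every exponent in the Hamiltonian of $\tilde\p_{\xi_k}\tilde\p^{-1}$ is orthogonal to $\tilde g_{j,m}$. By Step 1 one of these exponents lies over $\pm a_k$. Thus $a_k$ has a lift $\tilde a_k$ orthogonal to all $\tilde g_{j,m}$ with $j\neq k$.

Modulo $p_0$, the pairing with $\tilde\Gamma$ factors through the $\mathbb F_{p_0}$-space $V$ spanned by the vertices of multiplier $1$. The $a_k$ with $d_k=1$ form a basis of the coinvariants of $V$, by Lemma~\ref{L:dual}. The ring $\mathbb F_{p_0}[\Z/n]$ is local, so by Nakayama's lemma the translates of these $\tilde a_k$ span $V$. If $d_j=p_0$, then $\tilde g_{j,m}$ is orthogonal to all of them, and the claim follows.
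\end{proof}

Call $X\in R$ a \emph{variable} if, up to a scalar, it is a theta function cutting out a boundary divisor of a chart. Variables are homogeneous. Tilts and $D$ preserve $R$ and $\kk[C]$, so they send variables to variables.

\begin{corollary}\label{C:local}
There is a constant $c$ with the following property. For every large power $n$ of $p_0$ there are variables $Y_i$ on $\PP_n$, each a function of at most $c$ consecutive $b_m$, such that $\rho(Y_i)\in\LL^*\varphi(z_i)$ on $M$. The $Y_i$ and their deck translates are, up to units, boundary sections of the chart of Theorem~\ref{T:lift}.
\end{corollary}
\begin{proof}
Let $\theta_g=x^gF(y)$, with $g\in L_0$, be proportional to $\varphi(z_i)$, and let $\theta_{\tilde g}=x^{\tilde g}\tilde F$ be a lift. We have $F\neq1$. Otherwise $\pi g\geq0$, and the equations $\{g,\varpi_j\}=0$ would give $\pi g=0$.

The polynomial $\tilde F$ is irreducible, has nonnegative integer coefficients and restricts to $F$. So the number of $y_k$ occurring in it is bounded independently of $n$. The series $\log\tilde F=\log(x^{-\tilde g}\tilde\p^{-1}x^{\tilde g})$ involves only exponents with connected support. Therefore $\tilde F$ factors according to the connected components of the set of vertices occurring in it, and this set must be connected. So the divisor $Z$ of $\theta_{\tilde g}$ is pulled back along \eqref{E:window}, from a window of bounded length.

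Suppose that $Z$ depends on the flag $A$. The variety of sequences $(b_m)$ with product $1$ is irreducible and dominates every window. Over a general point of it, $\PP_n$ contains a whole flag variety. Each translate of $Z$ meets this flag variety in a nonempty proper subset. Now the product of the translates of $\theta_{\tilde g}$ is a unit times $\theta_{\bar g}$, where $\bar g\in\tilde L_0$ is the periodic lift of $g$. So $\theta_{\bar g}$ is a regular function on $\PP_n$ which is not constant on a flag variety. This is impossible.

Hence $Z$ is cut out by an irreducible function $Y_i$ of the $b_m$ in the window. It is a unit times $\theta_{\tilde g}$.
\end{proof}

\section{Reduction by the braid group}\label{S:red}

In this section $n$ is large compared with the lengths of the windows on which our functions depend. Two functions \emph{log-commute} if $\{f,f'\}\in\kk ff'$. Units log-commute with all homogeneous functions, so tilts preserve this relation among homogeneous functions.

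\subsection{The bracket of adjacent windows}

For $\beta\in\Phi^+$, let $\mathsf R_{\beta,m}$ and $\mathsf L_{\beta,m}$ be the derivations given by multiplying $b_m$ on the right and on the left by the root subgroup of $\pm\beta$. The next lemma is a form of the usual $r$-matrix description of the bracket.

\begin{lemma}\label{L:bracket}
Let $f$ be a homogeneous function of $b_a,\dots,b_m$, and let $f'$ be a homogeneous function of $b_{m+1},\dots,b_c$. Then, with nonzero constants $\kappa_\beta$,
\[
\{f,f'\}\in\kk ff'+\sum_{\beta\in\Phi^+}\kappa_\beta(\mathsf R_{\beta,m}f)(\mathsf L_{\beta,m+1}f').
\]
\end{lemma}
\begin{proof}
The seed is defined locally, so we may let the indices run over $\Z$. A frame $\gamma_j$ amounts to a decoration of $B_j$, that is, a lift to $G/N_+$. Regard functions as $G$-invariant functions of the decorated flags $A$ and $B_j$. Let $\mu_jf$ and $\mu_Af$ in $\g\cong\g^*$ be the derivatives of $f$ for the action on one flag. Put
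\[
\{f,f'\}'=\sum_{j>j'}\big((\mu_jf,\mu_{j'}f')-(\mu_jf',\mu_{j'}f)\big).
\]
For homogeneous $f$, the element $\mu_jf$ lies in the Lie algebra of $B_j$, with Cartan part a constant times $f$. So $(\mu_jf,\mu_jf')\in\kk ff'$, and likewise for $A$. Also $\mu_Af=-\sum\mu_jf$. Hence
\[
\{f,f'\}'\in\kk ff'+2\sum_{j>j'}(\mu_jf,\mu_{j'}f').
\]
Suppose that $f$ involves only $A$ and the $B_j$ with $j\leq m+1$, and $f'$ only $A$ and the $B_j$ with $j\geq m$. Then only the term $(\mu_{m+1}f,\mu_mf')$ remains. Expanding it in the frame $\gamma_m$ gives the stated formula for $\{\,,\}'$.

The same expansion shows that the minors and the $t_m$ in (C1) log-commute for $\{\,,\}'$. The only case needing comment is that of two flags $\gamma_mwB_\pm$ and $\gamma_mw'B_\pm$, with $w$ a prefix of $w'$. The term of $\beta$ vanishes unless $w^{-1}\beta<0$ and $w'^{-1}\beta>0$, and these conditions are incompatible. So $\{x^g,x^h\}'=\{g,h\}'x^{g+h}$ for some skew form on $L_0$.

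The bracket $\{\,,\}'$ preserves regularity along $D_k$. Apply it to $x^g$ and $(1+y_k)x^h$, where $\pi_k(g)=0$ and $\pi_k(h)=-1$. This gives $\{g,\varepsilon_k\}'=0$. So $\{\,\cdot\,,\varepsilon_k\}'=\kappa\{\,\cdot\,,\varepsilon_k\}$, and $\kappa$ is independent of $k$ by skew-symmetry and connectedness. Therefore $\{f,f'\}'-\kappa\{f,f'\}\in\kk ff'$ for all homogeneous $f$ and $f'$. Taking $f=e_{i,m}$ and $f'=e_{i,m+1}$ shows that $\kappa\neq0$.
\end{proof}

\subsection{An Euler formula}

Let $X=\theta_g$ be a variable, and let $\p$ be attached to its chart. The derivation $\partial_X=X^{-1}\{X,\cdot\,\}$ is conjugate under $\p$ to $x^h\mapsto\{g,h\}x^h$. So it is diagonalisable on $R[X^{-1}]$. Let $v_X^+(f)$ and $v_X^-(f)$ be the largest and smallest eigenvalues occurring in $f\neq0$. They are additive on products, so they extend to rational functions. Put
\[
\delta(X,f)=v_X^+(f)-v_X^-(f).
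\]
For homogeneous $f\in R$ this is a nonnegative element of $\{g,\Gamma\}$, and it vanishes exactly when $X$ and $f$ log-commute. It is unchanged when either function is multiplied by a unit, and it is invariant under tilts and $D$.

\begin{lemma}\label{L:delta}
Let $X$ and $X'$ be variables.
\begin{itemize}
\item[\textup{(a)}] $\delta(X,X')=\delta(X',X)$.
\item[\textup{(b)}] $v_X^-(f)=-v_X^+(Df)$ for $0\neq f\in\kk(y)$.
\item[\textup{(c)}] $\delta(X,D^{\pm1}X)>0$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The eigenspaces of $\partial_X$ grade the Poisson algebra $R[X^{-1}]$. Let $a=v_X^+(X')$. The rational function $\partial_{X'}^jX$ equals $(-a)^jX$ plus terms with $v_X^+<0$. So any polynomial in $\partial_{X'}$ which kills $X$ vanishes at $-a$. The same holds for $a=v_X^-(X')$. Thus $\delta(X',X)\geq\delta(X,X')$, and we conclude by symmetry.

(b) Since $\pi g$ lies in the cone of the chart, (S1) shows that the Hamiltonian of $\p$ involves only $a$ with $\{g,a\}\leq0$. Likewise that of $\p_-\p^{-1}$ involves only $a$ with $\{g,a\}\geq0$. So for $f\in R$, the number $v_X^+(f)$ is the maximum of $\{g,\cdot\,\}$ on the exponents of $f$, and $v_X^-(f)$ is its minimum on those of $\p_-f$. Now pass to quotients and use \eqref{E:DT}.

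(c) Suppose that $X$ and $X'=D^{-1}X$ log-commute. Then $\partial_X$ and $\partial_{X'}$ are simultaneously diagonalisable on $R[(XX')^{-1}]$, compatibly with $H$. So $\kk(y)$ is generated by common eigenvectors. By (b), $v_{X'}^+=-v_X^-$ on this field, and so $\partial_X+\partial_{X'}$ vanishes on it. Hence $XX'$ commutes with all $y_k$, that is, $XX'\in\kk[C]$. This is impossible, as $X$ has a zero on the generic fibre. The other sign follows from (a).
\end{proof}

\begin{proposition}\label{P:euler}
For any two variables $X$ and $X'$,
\[
\sum_{j\in\Z/2n}(-1)^j\delta(X,D^jX')=-(\wt X,\wt X').
\]
\end{proposition}
\begin{proof}
Write $\mathcal E(X,f)$ for the left side, with $X'$ replaced by any homogeneous rational function $f\neq0$. It is additive on products and vanishes on units. For $f\in\kk(y)$ we have $\delta(X,f)=v_X^+(f)+v_X^+(Df)$, so the sum telescopes to $0$. Hence $\mathcal E(X,f)$ is a linear function of $\wt f$.

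On variables $\mathcal E$ is symmetric, by Lemma~\ref{L:delta}(a). The weights of the variables $e_{i,m}$ span $Q$. So $\mathcal E$ is given by a symmetric bilinear form on $Q$. Invariance under tilts makes this form $W$-invariant, hence a multiple of $(\,,)$.

To find the multiple, fix $i$ and write $e_m=e_{i,m}$ and $\partial_m=\partial_{e_m}$. By Lemma~\ref{L:bracket}, $e_m$ and $e_{m'}$ log-commute unless $m'=m\pm1$. So $\mathcal E(e_0,e_0)=-2\delta$, where $\delta=\delta(e_0,e_1)=\delta(e_2,e_1)$. The same lemma gives scalars $\kappa,\kappa'$ with
\[
(\partial_0-\kappa)e_1=u\in\kk^*\,t_0^{\alpha_i}/e_0,\qquad(\partial_2-\kappa')e_1=u'\in\kk^*\,t_1^{-\alpha_i}/e_2.
\]
The derivations $\partial_{2m}$ commute, and $u$, $u'$ are linearly independent common eigenvectors. It follows that $(\partial_0,\partial_2)$ has eigenvalues $(\kappa\pm\delta,\kappa')$ on $u$ and $(\kappa,\kappa'\pm\delta)$ on $u'$. Each other $\partial_{2m}$ has the same eigenvalue on both.

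So $\sum_m\partial_{2m}$ has eigenvalue $0$ or $\pm2\delta$ on $u/u'$. This derivation descends to $\partial_{e_0}$ on $\PP_1$, and $u/u'$ restricts to a multiple of $t^{\alpha_i}$. By (C2) the eigenvalue is $\pm2d_i$. Thus $\delta=d_i$, and $\mathcal E(e_0,e_0)=-(\alpha_i,\alpha_i)$.
\end{proof}

\subsection{Shortening a window}

A subset of $\Phi^+$ is \emph{closed} if it contains every root which is a sum of two of its elements. The following lemma is of a familiar kind (compare~\cite{Pi}).

\begin{lemma}\label{L:closed}
If $\mathsf R$ and $\mathsf L$ are closed and $\mathsf R\cup\mathsf L=\Phi^+$, then there is $w\in W$ with $\Phi^+\cap w\Phi^+\subseteq\mathsf R$ and $\Phi^+\setminus w\Phi^+\subseteq\mathsf L$.
\end{lemma}
\begin{proof}
It suffices to show that the closure $\Psi$ of $\Phi^+\setminus\mathsf L$ has the form $\Phi^+\cap w\Phi^+$. We use induction on $|\mathsf L|$. If $\Psi\neq\Phi^+$, choose a simple root $\alpha\notin\Psi$. Then $\alpha\in\mathsf L$. As $\mathsf L$ is closed, the span of the root spaces of $\Phi^+\setminus\mathsf L$ is stable under $\mathrm{ad}\,\g_{-\alpha}$. So is the Lie algebra it generates, and therefore $s_\alpha\Psi\cup\{\alpha\}$ is closed. This set is the closure of the complement of the closed set $s_\alpha(\mathsf L\setminus\{\alpha\})$. By induction it equals $\Phi^+\cap w'\Phi^+$ for some $w'$. Take $w=s_\alpha w'$.
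\end{proof}

\begin{proposition}\label{P:short}
Let $f_i$ be homogeneous functions of $b_a,\dots,b_c$ such that $f_i$ and $D^jf_l$ log-commute for all $i,l$ and all $2\leq|j|\leq n$. Then a product of tilts and their inverses sends all the $f_i$, up to units, to functions of a single $b_m$ with $m$ even.
\end{proposition}
\begin{proof}
Suppose that $c>a$. Put
\[
\mathsf R=\{\beta\mid\mathsf R_{\beta,c}f_i=0\text{ for all }i\},\qquad\mathsf L=\{\beta\mid\mathsf L_{\beta,a}f_i=0\text{ for all }i\}.
\]
These sets are closed. Use $D^{\pm(c-a+1)}$ to move $f_l$ to a function $f'_l$ whose window starts at $c+1$. By Lemma~\ref{L:bracket},
\[
\sum_\beta\kappa_\beta(\mathsf R_{\beta,c}f_i)(\mathsf L_{\beta,c+1}f'_l)\in\kk f_if'_l.
\]
In each term the two factors involve disjoint sets of variables. The functions $f_i$ and $\mathsf R_{\beta,c}f_i$ have distinct weights for right multiplication of $b_c$ by $T$. So each term on the left vanishes, and $\mathsf R\cup\mathsf L=\Phi^+$.

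Choose $w$ by Lemma~\ref{L:closed}, and factor $b_m=p_mp'_m$ as in \eqref{E:tilt}. Then $f_i$ does not depend on $p'_c$, and it depends on $p_a$ only through a character of $t_a$. Up to a unit it is a function of $p'_ap_{a+1},\dots,p'_{c-1}p_c$. So $\tau_w^{-1}$ shortens the window by one, and it preserves the hypothesis.

By induction we reach a single index. The tilt $\tau_{w_0}$ changes its parity if necessary.
\end{proof}

\subsection{Proof of Theorem~\ref{T:cl}}

The first assertion is Lemma~\ref{L:M}. Take the variables $Y_i$ of Corollary~\ref{C:local}. They have weight $\pm\alpha_i$ for $i\in I_\pm$. Their deck translates belong to one chart, so $\delta(Y_i,D^jY_l)=0$ for even $j$. By Proposition~\ref{P:euler},
\[
\sum_{j\text{ odd}}\delta(Y_i,D^jY_l)=|(\alpha_i,\alpha_l)|.
\]
By Theorem~\ref{T:lift} and Lemma~\ref{L:delta}(a), every term is a nonnegative multiple of $\max(d_i,d_l)$. There are three cases.
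\begin{itemize}
\item If $i=l$, the sum is $2d_i$. The terms with $j=\pm1$ are positive by Lemma~\ref{L:delta}(c), so all the others vanish.
\item If $i$ and $l$ are adjacent, the sum is $\max(d_i,d_l)$, so exactly one term is nonzero. Its index $j_{il}$ is bounded independently of $n$, since functions with separated windows log-commute. (We first translate all the windows to begin near $0$.)
\item Otherwise all terms vanish.
\end{itemize}

The Dynkin diagram is a tree. So there are bounded integers $m_i$, even for $i\in I_+$ and odd for $i\in I_-$, with $m_l-m_i=j_{il}$ on every edge. The functions $X_i=D^{m_i}Y_i$ have weight $\alpha_i$. They depend on a common window of bounded length and satisfy the hypothesis of Proposition~\ref{P:short}.

Let $\tau$ be given by that proposition. It acts on weights by some $w\in W$. Up to units the $\tau X_i$ are regular functions of one $b_m\in B_+$, so their weights $w\alpha_i$ are all positive. Hence $w=1$, and $\tau X_i$ is a unit times $e_{i,m}$. Therefore $\tau Y_i$ is a unit times some $e_{i,m'}$, with $m'$ even for $i\in I_+$ and odd for $i\in I_-$.

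Restrict to $\PP_1$ and then to $M$, where units are constant. This gives $\tau\varphi(z_i)\in\LL^*z_i$ for all $i$.\qed

\end{document}
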